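\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\view}{view}
\DeclareMathOperator{\ord}{ord}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Combinatorial lines in the primes]{The primes contain combinatorial lines in every base}
\author{Claude}
\date{Autonomous unpublished manuscript}

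\begin{abstract}
We prove the density Hales--Jewett theorem in the primes. In any base $b$, every set of primes of positive relative density contains infinitely many families of $b$ primes obtained from one digit string by writing $0,1,\ldots,b-1$ in turn into a fixed non-empty set of positions. The number of these positions can be kept bounded. The theorem also holds with restricted digits, where it gives a Green--Tao theorem for Maynard's primes. For instance, the primes with no decimal digit $9$ contain infinitely many arithmetic progressions of length $72$, which is the greatest length possible.

There are three components to the proof. One is the density Hales--Jewett theorem of Furstenberg and Katznelson. Another is a relative form of that theorem, which we obtain from the hypergraph transference method that Tao developed for the Gaussian primes. The last is a sieve majorant which is pseudorandom on random combinatorial subspaces of digit strings.
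\end{abstract}

\maketitle

\section{Introduction}

One of the strongest extensions of Szemer\'edi's theorem is the density Hales--Jewett theorem of Furstenberg and Katznelson. Let $\Sigma$ be a finite alphabet. Take a word $\ell$ of length $n$ over $\Sigma\cup\{*\}$ in which the \emph{wildcard} $*$ occurs at least once, and let $\ell(a)\in\Sigma^n$ be the result of replacing each wildcard by the letter $a$. The words $\ell(a)$, $a\in\Sigma$, form a \emph{combinatorial line}.

\begin{theorem}[Density Hales--Jewett theorem]\label{dhj}\cite{fk}, \cite{polymath}
For every $k\ge2$ and $\delta>0$ there is $n_0(k,\delta)$ such that, if $|\Sigma|=k$ and $n\ge n_0(k,\delta)$, then every subset of $\Sigma^n$ with at least $\delta k^n$ elements contains a combinatorial line.
\end{theorem}

If words are read as expansions in base $b$, then a line is a $b$-term arithmetic progression of a very special kind. Green and Tao \cite{gt} extended Szemer\'edi's theorem in another direction, to relatively dense subsets of the primes. This raises the question of whether the two extensions can be combined. \emph{Do the primes, and their dense subsets, contain combinatorial lines in every base?} No improvement of the bounds in Theorem \ref{dhj} can decide this. The primes have density about $1/n$ among the words of length $n$, whereas the words in which a given letter occurs exactly $\lfloor n/k\rfloor$ times have density about $1/\sqrt n$ and contain no line.

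We answer the question affirmatively, and we allow the digits to be restricted. For a base $b\ge2$ and a set $D\subseteq\{0,\ldots,b-1\}$ with $|D|\ge2$, put
$$\K_n:=\Big\{\sum_{i=0}^{n-1}x_ib^i:\ x_0,\ldots,x_{n-1}\in D\Big\}.$$

\begin{theorem}[Lines in the primes]\label{main}
Let $b,D$ be as above, let $m\ge1$, and let $\delta>0$. There is a constant $C=C(b,m,\delta)$ such that the following holds for all $n\ge C$. If $A\subseteq\K_n$ is a set of primes with $|A|\ge\delta|D|^n/n$, then there are an integer $a\ge0$ and a set $I$ of positions with $1\le|I|\le C$ such that
$$a+u\sum_{i\in I}b^i\in A\qquad\hbox{for all }u\in\K_m.$$
The windows $\{i,\ldots,i+m-1\}$, $i\in I$, are disjoint subsets of $\{1,\ldots,\lfloor n/2\rfloor-1\}$, and the digits of $a$ in these windows are zero.
\end{theorem}

For $m=1$ the configuration is a combinatorial line. In general it is both an $m$-dimensional combinatorial subspace and a homothetic copy of $\K_m$. At most $|D|^{\lceil n/2\rceil}$ elements of $\K_n$ are smaller than $b^{n/2}$, and we can discard them, so the wildcards need never fall among leading zeros.

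Allowing all digits, first with $m=1$ and then with $b=2$ and $2^m\ge k$, gives the following.

\begin{corollary}[Density Hales--Jewett theorem in the primes]\label{full}
Let $A$ be a set of primes of positive upper relative density.
\begin{itemize}
\item[(i)] For each $b\ge2$ there is $C$ such that the base $b$ expansions of the elements of $A$ contain infinitely many combinatorial lines with at most $C$ wildcards.
\item[(ii)] For each $k\ge2$ there is $C$ such that $A$ contains infinitely many $k$-term arithmetic progressions whose common difference is a sum of at most $C$ powers of two.
\end{itemize}
\end{corollary}

Our second application is to a polynomially sparse set of primes. Maynard \cite[Theorem 1.1]{maynard} proved that for each $a_0\in\{0,\ldots,9\}$ and large $X$, the number of primes below $X$ with no decimal digit $a_0$ has order $X^{\log9/\log10}/\log X$.

\begin{corollary}[Progressions of primes with a missing digit]\label{missing}
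Let $A$ have positive upper relative density in the primes with no decimal digit $a_0$. Let $F$ be a finite non-empty set of non-negative integers with no digit $a_0$, all of the same length if $a_0=0$. Then $A$ contains infinitely many sets $a+\rho F$ with $a\in\Z$ and $\rho$ a positive integer.

In particular, the primes with no digit $9$ contain infinitely many arithmetic progressions of length $72$, and none of length $73$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{missing} assuming Theorem \ref{main}]
Take $b=10$ and $D=\{0,\ldots,9\}\setminus\{a_0\}$. By Maynard's theorem, $|A\cap[1,10^n)|$ is not $o(9^n/n)$. Since $\sum_{j\le n}9^j/j=O(9^n/n)$, neither is $|A\cap\K_n|$. Now apply Theorem \ref{main}, with $m$ chosen so that $F\subseteq\K_m$. Walker and Walker \cite[Theorem 1.1]{ww} showed that the longest progressions of non-negative integers with no digit $9$ have $72$ terms, one example being $0,125,250,\ldots,8875$. This gives the last assertion.
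\end{proof}

Let us compare these statements with earlier work. Leng and Sawhney \cite{ls} proved Vinogradov's three primes theorem for primes with a missing digit in a large base. Han, Rahimi and Yang \cite{hry} counted three-term progressions of unrestricted primes whose common difference has restricted digits, under a Fourier-analytic condition on $D$. Both papers use the circle method and concern three primes. We know of no earlier theorem giving infinitely many four-term progressions of primes with a missing digit, or giving Corollary \ref{full}(i) for any $b\ge3$. The narrow progressions of Tao and Ziegler \cite{tz}, most recently sharpened by Shao \cite{shao}, yield Corollary \ref{full}(ii) with $O(\log\log X)$ powers of two for primes of size $X$, rather than a bounded number. The quasipolynomial bounds for Szemer\'edi's theorem announced in \cite{openai} do not reach sets as sparse as those in Corollary \ref{missing}.

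Our starting point is Tao's proof that the Gaussian primes contain constellations of every shape \cite{tao}. Its key idea is that the transference argument of \cite{gt} does not need a group. It works on any product of finite sets, provided that each of the functions being counted ignores one of the coordinates. Lines have this structure: moving wildcards to positions occupied by the letter $c$, and writing $c$ in the positions they leave, does not change the point $\ell(c)$. (Such \emph{insensitivity} is also central to \cite{fk} and \cite{polymath}.) We use this to prove a relative version of Theorem \ref{dhj}. We also use two later simplifications of transference: the densification argument of Conlon, Fox and Zhao \cite{cfz}, and the duality proof of the dense model theorem \cite{gowers}, \cite{rttv}.

Two further difficulties have to be overcome. First, a dense model must be built which serves many different product structures at once. For this the majorant has to be uniformly distributed against long products of dual functions, using only correlations of bounded order. In a group one handles such products by translating variables, as in \cite{zhao} and \cite{tz}. Here there are no translations, and independent random lines through a point typically share no wildcard. We solve this by showing each point a small part of the wildcard set, a part which is hidden from the other points of the line. Second, the $W$-trick cannot be carried out by an affine change of variable, since that would destroy the digits. Instead we change digits only in long repeated blocks, which we place at random positions.

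Sections \ref{pseudo-sec}--\ref{dual-sec} prove the relative theorem. Sections \ref{primes-sec}--\ref{series-sec} construct the majorant and deduce Theorem \ref{main}. We write $[M]:=\{1,\ldots,M\}$.

\section{Pseudorandom measures on words}\label{pseudo-sec}

Fix an alphabet $\Sigma$ of size $k\ge2$, and set
$$t:=2^{k(k-1)}.$$
In the application the majorant will be restricted to a randomly chosen subspace, so we build randomness into the definition.

\begin{definition}[Pseudorandom measure]\label{pseudo-def}
Let $\omega$ range over a finite probability space, and for each $\omega$ let $\nu_\omega:\Sigma^M\to[0,\infty)$ be a function. Let $\eta>0$, and let $B\ge1$ be an integer. We call $\nu$ \emph{$(\eta,B)$-pseudorandom} if for all $1\le s\le t$ it obeys the \emph{linear forms condition}
\begin{equation}\label{lfc}
\Big|\E_\omega\prod_{l=1}^s\nu_\omega(v_l)-1\Big|\le\eta\quad\hbox{for all distinct }v_1,\ldots,v_s\in\Sigma^M,
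\end{equation}
and the \emph{moment condition}
\begin{equation}\label{moment}
\E_\omega\prod_{l=1}^s\nu_\omega(v_l)\le M^B\quad\hbox{for all }v_1,\ldots,v_s\in\Sigma^M.
\end{equation}
\end{definition}

\begin{example}
Let $S$ be a random subset of $\Sigma^M$ such that the events $v\in S$ are $t$-wise independent and have probability $1/M$. Then $M1_S$ is $(\eta,t)$-pseudorandom for every $\eta>0$.
\end{example}

\begin{theorem}[Relative density Hales--Jewett theorem]\label{relative}
For each $k\ge2$ and $0<\delta\le1$ there is $\eta=\eta(k,\delta)>0$ with the following property. For each $B$ there is $\lambda=\lambda(k,\delta,B)$ such that, if $M$ is large enough in terms of $k,\delta,B$, if $\nu$ is $(\eta,B)$-pseudorandom on $\Sigma^M$, and if the functions $0\le f_\omega\le\nu_\omega$ satisfy
$$\E_\omega\E_{v\in\Sigma^M}f_\omega(v)\ge\delta,$$
then for some $\omega$ the support of $f_\omega$ contains a combinatorial line with at most $2\lambda$ wildcards.
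\end{theorem}

\begin{remark}
It is essential that $t$ does not depend on $\delta$. The density of the primes relative to the sieve majorant decreases as we ask for more of its correlations, so a dependence on $\delta$ would make the application circular.
\end{remark}

\section{Labels and views, and outline of the proof of Theorem \ref{relative}}\label{label-sec}

In Sections \ref{label-sec}--\ref{dual-sec}, $\nu$ is $(\eta,B)$-pseudorandom with $\eta\le1/2$, we have $0\le f_\omega\le\nu_\omega$, and $d\ge1$ is an integer. Implied constants depend only on $k$ unless a subscript says otherwise. We take $\lambda$ sufficiently large in terms of $k,d,B,\eta$, and of the parameters $\eps$ and $K$ when they occur. We then take $M$ sufficiently large in terms of all of these. In particular $1/M\le\eta$.

We first construct a random copy of $\Sigma^d$ inside $\Sigma^M$.

\begin{definition}[Labels]
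A \emph{frozen label} is a letter of $\Sigma$. An \emph{active label} is a triple $(j,a,c)\in[d]\times\Sigma\times\Sigma$ with $a\ne c$. Let $\xi=(\xi_1,\ldots,\xi_M)$ consist of independent random labels, which are also independent of $\omega$. Each $\xi_i$ is a uniformly chosen active label with probability $\lambda/M$, and a uniformly chosen frozen label otherwise.
\end{definition}

\begin{definition}[Views]
For $y\in\Sigma^d$ define a map from labels to $\Sigma\times\Sigma$ by
$$\view_y(c):=(c,c),\qquad
\view_y(j,a,c):=\begin{cases}(a,c)&\hbox{if }y_j=a,\\ (y_j,y_j)&\hbox{if }y_j\ne a.\end{cases}$$
Let $V_y:=(\view_y(\xi_i))_{i\in[M]}$, and let $X_y\in\Sigma^M$ be the word formed by the first components of $V_y$. Put
$$F_y:=f_\omega(X_y),\qquad N_y:=\nu_\omega(X_y).$$
\end{definition}

Thus $X_y$ keeps the frozen letters, and has the letter $y_j$ wherever the label is of the form $(j,a,c)$. The view $V_y$ records this word and also exposes some of the active positions. By \eqref{lfc} we have $|\E N_y-1|\le\eta$.

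\begin{example}
Let $\Sigma=\{0,1,2\}$ and $d=1$. The label $(1,0,2)$ has the views $(0,2)$, $(1,1)$, $(2,2)$ from the points $y=0,1,2$ respectively. The point $0$ can tell that the position is active. The point $2$ cannot distinguish it from a frozen $2$.
\end{example}

\begin{definition}[Insensitive functions]
Let $\ell$ be a line in $\Sigma^d$ with wildcard set $T\subseteq[d]$, and let $c\in\Sigma$. Put
$$\LL_{\ell,c}:=\{c\}\cup\{(j,a,c):j\in T,\ a\ne c\},\qquad J_{\ell,c}(\xi):=\{i:\xi_i\in\LL_{\ell,c}\}.$$
A real function $h(\omega,\xi)$ is \emph{$(\ell,c)$-insensitive} if it is unchanged whenever the labels in the positions $J_{\ell,c}(\xi)$ are permuted.
\end{definition}

For fixed $\ell$ the sets $\LL_{\ell,c}$ are disjoint. Every label in $\LL_{\ell,c}$ has the view $(c,c)$ from $\ell(c)$. Hence
\begin{equation}\label{view-insens}
\hbox{every function of $(\omega,V_{\ell(c)})$ is $(\ell,c)$-insensitive.}
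\end{equation}

\begin{definition}[Cut seminorm]\label{cut-def}
For $y\in\Sigma^d$ and a real function $\varphi(\omega,\xi)$, put
$$\|\varphi\|_y:=\sup\Big|\E\,\varphi\prod_{c\ne a}h_c\Big|.$$
The supremum is over all lines $\ell$ and letters $a$ with $\ell(a)=y$, and all $(\ell,c)$-insensitive functions $h_c$ with values in $[-1,1]$.
\end{definition}

Note that $|\E\varphi|\le\|\varphi\|_y$. Let $G$ be the event that each frozen label occurs at least $M/(2k)$ times, each active label occurs at least $B+2$ times, and at most $2\lambda$ positions are active. By Chebyshev's inequality and our choice of parameters,
\begin{equation}\label{good}
\P(G)\ge1-\eta.
\end{equation}
We shall twice use the following bound, valid for large $M$:
\begin{equation}\label{binom}
\binom{s+z}{s}\ge\frac{z^{B+2}}{(B+2)!}\ge M^{B+1}\qquad\hbox{if }s\ge B+2\hbox{ and }z\ge\frac{M}{8k^2}.
\end{equation}

Theorem \ref{relative} follows from Theorem \ref{dhj} and the next two results.

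\begin{theorem}[Generalized von Neumann theorem]\label{gvn}
Let $\ell$ be a line in $\Sigma^d$. For each $c\in\Sigma$ let $h_c$ be $(\ell,c)$-insensitive, with $|h_c|\le N_{\ell(c)}+1$. Then for every $a\in\Sigma$,
$$\E\,1_G\prod_{c\in\Sigma}h_c=O\Big(\big(\|h_a\|_{\ell(a)}+\eta\big)^{4^{-k}}\Big).$$
\end{theorem}

\begin{theorem}[Structure theorem]\label{structure}
Let $\eps>0$, and let $\eta$ be small enough in terms of $k$ and $\eps$. Then for each $y\in\Sigma^d$ there is a function $g_y$ of $(\omega,V_y)$, with values in $[0,1]$, such that $\|F_y-g_y\|_y\le\eps$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{relative} assuming Theorems \ref{gvn} and \ref{structure}]
Put $d:=n_0(k,\delta/16)$ and $\kappa:=(\delta/16)^{k+1}(k+1)^{-d}$. Choose $\eps\le\delta/4$ small in terms of $k,\kappa$, and then $\eta\le\eps$ as required by Theorem \ref{structure}. These choices depend only on $k$ and $\delta$.

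The letters of $X_y$ are independent. The law of each has density with respect to the uniform law on $\Sigma$ of mean square at most $1+k\lambda^2/M^2$. So the law of $X_y$ is within $((1+k\lambda^2/M^2)^M-1)^{1/2}$ of the uniform law in $\ell^1$, and this tends to zero as $M\to\infty$. Since $\E_\omega f_\omega(v)\le2$ for all $v$, we get $\E F_y\ge\delta/2$. The functions of Theorem \ref{structure} therefore satisfy $\E g_y\ge\delta/4$.

With probability at least $\delta/8$, the average of $g_y$ over $y\in\Sigma^d$ is at least $\delta/8$. When this happens, the set $\{y:g_y\ge\delta/16\}$ has density at least $\delta/16$, and so contains a line by Theorem \ref{dhj}. There are fewer than $(k+1)^d$ lines in $\Sigma^d$, so one of them, say $\ell$, satisfies
$$\E\prod_{c\in\Sigma}g_{\ell(c)}\ge\kappa.$$
Write $\prod_cF_{\ell(c)}-\prod_cg_{\ell(c)}$ as a telescoping sum of $k$ products, each with one factor $F_{\ell(a)}-g_{\ell(a)}$. By \eqref{view-insens}, Theorem \ref{gvn} applies to each product. Using \eqref{good}, we obtain
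$$\E\,1_G\prod_{c\in\Sigma}F_{\ell(c)}\ge\kappa-\eta-O\big((\eps+\eta)^{4^{-k}}\big)>0.$$
So there is an outcome in $G$ with $f_\omega(X_{\ell(c)})>0$ for all $c$. The words $X_{\ell(c)}$ form a line in $\Sigma^M$. Its wildcards are the positions carrying an active label whose first entry is a wildcard position of $\ell$. On $G$ there are between $1$ and $2\lambda$ of these.
\end{proof}

\section{A generalized von Neumann theorem for lines}\label{gvn-sec}

In this section we prove Theorem \ref{gvn}. We first exhibit a hypergraph system in the sense of \cite{tao}, and then densify as in \cite{cfz}.

Fix $\ell$ and write $J_c:=J_{\ell,c}(\xi)$. Let $\gamma$ consist of the following data: $\omega$, the sets $J_c$, the labels outside these sets, and the number of occurrences of every label. Let $u_c$ be the arrangement of the labels on $J_c$. Given $\gamma$, the $u_c$ are independent and uniformly distributed on their ranges. A function is $(\ell,c)$-insensitive exactly when it depends only on $\gamma$ and $(u_e)_{e\ne c}$. The event $G$ is determined by $\gamma$, and we write $\E'$ for expectation conditioned on $G$.

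Let $u_c^0,u_c^1$ ($c\in\Sigma$) be copies of the $u_c$, all independent given $\gamma$. For a tuple $\sigma$ of zeros and ones we write $u^\sigma:=(u_e^{\sigma_e})_e$, and we suppress $\gamma$ from the notation. Put $\bar N_c:=(N_{\ell(c)}+1)/2$.

\begin{lemma}[Linear forms estimate]\label{fibre}
For any set $\mathcal S$ of pairs $(c,\sigma)$ with $c\in\Sigma$ and $\sigma\in\{0,1\}^{\Sigma\setminus\{c\}}$,
$$\E'\prod_{(c,\sigma)\in\mathcal S}\bar N_c(u^\sigma)=1+O(\eta).$$
\end{lemma}

\begin{proof}
By expanding the product, it is enough to prove this with $N_{\ell(c)}$ in place of $\bar N_c$. There are at most $k2^{k-1}\le t$ words $X_{\ell(c)}(u^\sigma)$, and they are independent of $\omega$.

The word $X_{\ell(c)}(u^\sigma)$ equals $c$ throughout $J_c$. On $J_e$, for $e\ne c$, it equals $c$ at the active positions of $u_e^{\sigma_e}$ and $e$ elsewhere. On $G$ every $J_e$ has an active position, so words with different values of $c$ are distinct. Words with the same $c$ are also distinct, unless $u_e^0$ and $u_e^1$ have the same active positions for some $e$. By \eqref{binom} this has probability at most $kM^{-B-1}$. We apply \eqref{moment} on this exceptional event and \eqref{lfc} off it. The total error is $O(\eta+1/M)=O(\eta)$.
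\end{proof}

\begin{proposition}[Densification]\label{densify}
Suppose that $h_e$ is $(\ell,e)$-insensitive and $|h_e|\le\bar N_e$ for each $e\in\Sigma$. For any $c\in\Sigma$ there is an $(\ell,c)$-insensitive function $h'_c$, vanishing off $G$ and with $|h'_c|\le1/2$, such that
$$\Big|\E'\prod_{e\in\Sigma}h_e\Big|^2=O\Big(\Big|\E'h'_c\prod_{e\ne c}h_e\Big|+\eta^{2^{1-k}}\Big).$$
\end{proposition}

\begin{proof}
Define
$$\Psi:=\E_{u_c}\prod_{e\ne c}h_e,\qquad\Psi^*:=\E_{u_c}\prod_{e\ne c}\bar N_e,$$
and let $\tilde\Psi:=\max(-1,\min(\Psi,1))$. These functions are $(\ell,c)$-insensitive, and $|\Psi|\le\Psi^*$. By Cauchy--Schwarz and Lemma \ref{fibre},
\begin{equation}\label{d1}
\Big|\E'\prod_eh_e\Big|^2=|\E'h_c\Psi|^2=O\big(\E'\bar N_c\Psi^2\big).
\end{equation}

We claim that
\begin{equation}\label{d2}
\E'(\bar N_c-1)\Psi^2=O(\eta^{2^{1-k}}).
\end{equation}
For $e\ne c$ let $H_e$ be the product of the two copies of $h_e$ obtained by setting $u_c=u_c^0$ and $u_c=u_c^1$. Define $P_e$ from $\bar N_e$ in the same way. Then $|H_e|\le P_e$, and neither function depends on $u_e$. For $S\subseteq\Sigma\setminus\{c\}$ put
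$$Q_S:=\E'\prod_{\sigma\in\{0,1\}^S}\Big((\bar N_c-1)(u^\sigma)\prod_{e\notin S\cup\{c\}}H_e(u^\sigma)\Big)\prod_{e\in S}\ \prod_{\sigma\in\{0,1\}^{S\setminus\{e\}}}P_e(u^\sigma),$$
where $\sigma$ is extended by zero to the rest of $\Sigma\setminus\{c\}$. The left side of \eqref{d2} is $Q_\emptyset$.

Let $e\notin S\cup\{c\}$. The factor $\prod_{\sigma\in\{0,1\}^S}H_e(u^\sigma)$ does not involve $u_e^0$, and is bounded in magnitude by $Y:=\prod_{\sigma\in\{0,1\}^S}P_e(u^\sigma)$. Let $Z$ be the product of all the other factors in $Q_S$. Cauchy--Schwarz and Lemma \ref{fibre} give
$$|Q_S|^2\le\E'Y\cdot\E'\big(Y(\E_{u_e^0}Z)^2\big)=O(Q_{S\cup\{e\}}).$$
When $S=\Sigma\setminus\{c\}$ no factor $H_e$ is left. Expanding the factors $\bar N_c-1$ then writes $Q_S$ as a signed sum of $O(1)$ averages of the type in Lemma \ref{fibre}, with equally many of each sign. So $Q_{\Sigma\setminus\{c\}}=O(\eta)$, and $k-1$ applications of the last display prove \eqref{d2}.

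Lemma \ref{fibre} also shows that $\E'\Psi^*$ and $\E'(\Psi^*)^2$ equal $1+O(\eta)$, so that $\E'(\Psi^*-1)^2=O(\eta)$. Pointwise we have $0\le\Psi(\Psi-\tilde\Psi)\le\Psi^*|\Psi^*-1|$. Hence
\begin{equation}\label{d3}
\E'\Psi^2=\E'\tilde\Psi\Psi+O(\eta^{1/2})=\E'\tilde\Psi\prod_{e\ne c}h_e+O(\eta^{1/2}).
\end{equation}
The proposition follows from \eqref{d1}, \eqref{d2} and \eqref{d3}, with $h'_c:=\frac121_G\tilde\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gvn}]
After halving the functions we may assume that $|h_c|\le\bar N_c$. Apply Proposition \ref{densify} to each $c\ne a$ in turn. This is legitimate because $|h'_c|\le1/2\le\bar N_c$. We obtain
$$\E'\prod_ch_c=O\Big(\Big|\E'h_a\prod_{c\ne a}h'_c\Big|^{2^{1-k}}+\eta^{4^{1-k}}\Big).$$
The $h'_c$ vanish off $G$ and $\P(G)\ge1/2$, so the average on the right has magnitude at most $2\|h_a\|_{\ell(a)}$. As $\|h_a\|_{\ell(a)}=O(1)$, the theorem follows.
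\end{proof}

\section{Products of dual functions, and the proof of Theorem \ref{structure}}\label{dual-sec}

Fix $y\in\Sigma^d$. A \emph{dual function} is a function of the form
$$\D=\E\Big(\prod_{c\ne a}h_c\ \Big|\ \omega,V_y\Big),$$
with $\ell,a,h_c$ as in Definition \ref{cut-def}. Dual functions take values in $[-1,1]$, and they form a compact set which is closed under negation. If $\varphi$ is a function of $(\omega,V_y)$, then $\|\varphi\|_y=\max_\D\E\,\varphi\D$.

The next proposition is the reason for exposing active positions in $V_y$. It controls a product of any length using correlations of order at most $t$.

\begin{proposition}[Uniform distribution property]\label{udp}
For any dual functions $\D_1,\ldots,\D_K$,
$$\E\,(N_y-1)\D_1\cdots\D_K=O(\eta^{1/t}).$$
\end{proposition}

\begin{proof}
Let $\D_l$ come from the line $\ell_l$ with wildcard set $T_l$, the letter $a_l$, and the functions $h_{l,c}$. Note that $y_j=a_l$ for $j\in T_l$. Let $\xi^1,\ldots,\xi^K$ be copies of $\xi$ which share the same view $V_y$, are conditionally independent given that view, and are independent of $\omega$. The quantity to be estimated equals
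\begin{equation}\label{copies}
\E\,(\nu_\omega(X_y)-1)\prod_{l=1}^K\prod_{c\ne a_l}h_{l,c}(\omega,\xi^l).
\end{equation}
Since views are computed position by position, the \emph{columns} $(\xi^1_i,\ldots,\xi^K_i)$, $i\in[M]$, are independent and identically distributed.

Let $\Pi$ be the set of pairs $(a,c)$ with $a\in\{a_1,\ldots,a_K\}$ and $c\ne a$. Thus $2^{|\Pi|}\le t$. For $(a,c)\in\Pi$ we single out two possible columns,
$$\alpha_{a,c}:=\big((j_{l,a},a,c)\big)_{l=1}^K,\qquad\beta_c:=(c,\ldots,c).$$
Here $j_{l,a}$ is a fixed index $j$ with $y_j=a$, chosen to lie in $T_l$ when $a_l=a$.

The labels with view $(a,c)$ are the triples $(j,a,c)$ with $y_j=a$. There are between $1$ and $d$ of them, and they are equally likely. So a column equals $\alpha_{a,c}$ with probability at least $\lambda/(Mk^2d^{K+1})$. A column equals $\beta_c$ whenever its view is $(c,c)$ and none of its entries is active. This has probability at least $(1-\lambda/M)/k-K\lambda/M\ge1/(2k)$.

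Fix disjoint sets $I_a\subseteq[M]$, $a\in\Sigma$, of size $\lfloor M/k\rfloor$. For $(a,c)\in\Pi$, let $J_{a,c}$ be the set of positions in $I_a$ whose column is $\alpha_{a,c}$ or $\beta_c$. Let $Y_{a,c}\subseteq J_{a,c}$ consist of those whose column is $\alpha_{a,c}$. The sets $J_{a,c}$ are disjoint. Let $G'$ be the event that
$$|Y_{a,c}|\ge B+2\quad\hbox{and}\quad|J_{a,c}\setminus Y_{a,c}|\ge\frac M{8k^2}\qquad\hbox{for all }(a,c)\in\Pi.$$
Since $\lambda$ and $M$ are large, Chebyshev's inequality gives $\P(G')\ge1-\eta$. The event $G'$ and the word $X_y$ are jointly independent of $\omega$, so by \eqref{lfc} the complement of $G'$ contributes at most $3\eta$ in magnitude to \eqref{copies}.

Now condition on $\omega$, the sets $J_{a,c}$, the columns outside these sets, and the sizes $|Y_{a,c}|$. This determines whether $G'$ holds. The $Y_{a,c}$ become independent uniformly random subsets of the $J_{a,c}$ of the prescribed sizes.

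If $a_l=a$, then the $l$th entries of $\alpha_{a,c}$ and $\beta_c$ both belong to $\LL_{\ell_l,c}$. Changing $Y_{a,c}$ therefore only permutes the labels of $\xi^l$ inside $J_{\ell_l,c}(\xi^l)$, and leaves $h_{l,c}(\omega,\xi^l)$ unchanged. Grouping the factors according to the pair $(a_l,c)$, we can write the double product in \eqref{copies} as $\prod_{\pi\in\Pi}b_\pi$, where $|b_\pi|\le1$ and $b_\pi$ does not depend on $Y_\pi$.

For any real function $\varphi$ of $Y=(Y_\pi)_{\pi\in\Pi}$, one application of Cauchy--Schwarz in each variable gives the box norm inequality (cf.\ \cite[Section 3]{tao})
$$\Big|\E_Y\,\varphi\prod_{\pi\in\Pi}b_\pi\Big|^{2^{|\Pi|}}\le\E_{Y^0,Y^1}\prod_{\sigma\in\{0,1\}^\Pi}\varphi(Y^\sigma),$$
where $Y^0,Y^1$ are independent copies of $Y$. Together with H\"older's inequality, this bounds the contribution of $G'$ to \eqref{copies} by
\begin{equation}\label{box}
\Big(\E\,1_{G'}\prod_{\sigma\in\{0,1\}^\Pi}\big(\nu_\omega(X_y(Y^\sigma))-1\big)\Big)^{1/2^{|\Pi|}}.
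\end{equation}

On $J_{a,c}$, the word $X_y$ equals $a$ on $Y_{a,c}$ and $c$ elsewhere. So the words in \eqref{box} are distinct unless $Y^0_\pi=Y^1_\pi$ for some $\pi$. On $G'$ this has probability $O(M^{-B-1})$, by \eqref{binom}. Fix the words, expand the product, and average over $\omega$. If the words are distinct, the main terms cancel and \eqref{lfc} gives $O(\eta)$. Otherwise \eqref{moment} gives $O(M^B)$. Thus \eqref{box} is $O(\eta^{1/t})$.
\end{proof}

The structure theorem now follows by the duality argument of \cite{gowers} and \cite{rttv}.

\begin{proof}[Proof of Theorem \ref{structure}]
Suppose that there is no such $g_y$. By the minimax theorem, some convex combination $\psi$ of dual functions satisfies $\E(F_y-g)\psi>\eps$ for every $[0,1]$-valued function $g$ of $(\omega,V_y)$. Take $g=1_{\psi>0}$ and write $\psi_+:=\max(\psi,0)$. Since $0\le F_y\le N_y$, we get
$$\E(N_y-1)\psi_+>\eps.$$
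Choose a polynomial $P$, depending only on $\eps$, with $|P(x)-\max(x,0)|\le\eps/6$ on $[-1,1]$. As $\E(N_y+1)\le3$, we have $\E(N_y-1)P(\psi)>\eps/2$. But each positive power of $\psi$ is a convex combination of products of dual functions, and $|\E(N_y-1)|\le\eta$. Proposition \ref{udp} therefore gives $\E(N_y-1)P(\psi)=O_\eps(\eta^{1/t})$. This is a contradiction when $\eta$ is small.
\end{proof}

The proof of Theorem \ref{relative} is now complete.

\section{Lines in the primes: reduction to three estimates}\label{primes-sec}

We turn to Theorem \ref{main}. Fix $b,D,m,\delta$. Take the alphabet $\Sigma:=\K_m$, so that $k=|D|^m$, and let $t$ be as before. From now on implied constants may depend on $b$ and $m$. We shall choose an integer $w\ge b^m$, large in terms of $b,m,\delta$, and then take $n$ large in terms of $w$. The notation $o(1)$ refers to the limit $n\to\infty$ with all other parameters, including $w$, held fixed. We write $\mu$, $\phi$, $\tau$ for the M\"obius, Euler and divisor functions, and $p$ always denotes a prime.

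Our substitute for the $W$-trick uses the numbers
$$r:=w!,\qquad U:=1+b^m+b^{2m}+\cdots+b^{(r-1)m},\qquad W:=bU,\qquad\vartheta:=\frac{\phi(W)}W.$$
Every prime $p\le w$ divides $W$. This is clear if $p\mid b$. If $b^m\equiv1\pmod p$, then $U\equiv r\equiv0\pmod p$. In the remaining case $p$ divides $U=(b^{mr}-1)/(b^m-1)$ by Fermat's little theorem.

\begin{definition}[Random subspace]\label{subspace}
Put $M:=\lfloor n^{1/4}\rfloor$ and $L:=\lfloor n/(4M)\rfloor$. Choose $\ii=(i_1,\ldots,i_M)$ with the $i_j$ independent and uniform among the integers in $((2j-2)L,(2j-1)L]$. The $j$th \emph{block} is the set of positions $\{i_j,\ldots,i_j+mr-1\}$. Independently choose a uniform element of $\K_n$, and let $x_*$ be the integer obtained from it by replacing all digits in the blocks by zeros. Put $\omega:=(\ii,x_*)$ and
$$h(v):=U\sum_{j=1}^Mv_jb^{i_j},\qquad\Phi_\omega(v):=x_*+h(v)\qquad(v\in\Sigma^M).$$
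\end{definition}

For large $n$ we have $mr\le L$, so the blocks are disjoint subsets of $\{1,\ldots,\lfloor n/2\rfloor-1\}$. The number $\Phi_\omega(v)$ has $r$ copies of the $m$-digit string $v_j$ in its $j$th block. Thus $\Phi_\omega$ is an injection from $\Sigma^M$ to $\K_n$. Since $i_j\ge1$, we also have
\begin{equation}\label{modW}
\Phi_\omega(v)\equiv x_*\pmod W\qquad\hbox{for all }v.
\end{equation}

\begin{lemma}[Sampling]\label{sample}
Uniformly in $A\subseteq\K_n$ and $v\in\Sigma^M$,
$$\P(\Phi_\omega(v)\in A)\ge\frac{|A|}{2|D|^n}-o(1/n).$$
\end{lemma}

\begin{proof}
For $x\in\K_n$, let $Z_j(x)$ count the possible values of $i_j$ for which the corresponding block of $x$ consists of $r$ copies of $v_j$. Then
$$\P(\Phi_\omega(v)=x)=|D|^{-n}\prod_{j=1}^M\frac{Z_j(x)}{L|D|^{-mr}}.$$
For uniform $x$, the variable $Z_j$ has mean $L|D|^{-mr}$. It depends on at most $2L$ independent digits, and changing one of them changes it by at most $mr$. By the bounded differences inequality \cite{mcd}, the $j$th factor is smaller than $1-1/(2M)$ with probability at most $\exp(-cL/M^2)$, where $c>0$ is independent of $n$. Since $L/M^2\ge n^{1/4}/5$ for large $n$, the product is at least $(1-1/(2M))^M\ge1/2$ for all but a proportion $o(1/n)$ of the $x$.
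\end{proof}

The first of our three estimates says that the upper half of the digits supplies a positive level of distribution. Results of this kind go back to Dartyge and Mauduit \cite{dm} and Konyagin \cite{konyagin}; we shall prove the form that we need.

\begin{proposition}[Level of distribution]\label{level}
There is $\theta=\theta(b)\in(0,1/2)$ with the following property. Let $z:=\sum_{n/2\le i<n}x_ib^i$, with the $x_i$ independent and uniform in $D$. Let $W'$ be a fixed positive integer divisible by every prime $p\le b$, and let $\Gamma\ge1$ be a fixed integer. Then
$$\sum_{\substack{q\le b^{\theta n}\\(q,W')=1}}\tau(q)^\Gamma\max_{c,c'}\Big|\P\big(z\equiv c\ (q),\ z\equiv c'\ (W')\big)-\frac1q\P\big(z\equiv c'\ (W')\big)\Big|=o(n^{-\Gamma}).$$
\end{proposition}

Next we define the majorant, a smoothed Goldston--Y{\i}ld{\i}r{\i}m divisor sum as in \cite{tao}. Fix a smooth function $\chi:\R\to[0,1]$, supported on $[-1,1]$, with $\chi(0)=1$. Put $c_\chi:=\int_0^\infty\chi'(x)^2\,dx>0$ and $R:=b^{\theta n/(2t)}$. For $x\in\Z$ let
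\begin{equation}\label{nudef}
\nu(x):=\frac{\vartheta\log R}{c_\chi}\Big(\sum_{d\mid x,\ (d,W)=1}\mu(d)\chi\Big(\frac{\log d}{\log R}\Big)\Big)^2.
\end{equation}
This function is periodic. Let $S(h_1,\ldots,h_s)$ be the mean of $\prod_{l=1}^s\nu(x+h_l)$ as $x$ runs over a period.

\begin{proposition}[Goldston--Y{\i}ld{\i}r{\i}m correlation estimate]\label{gy}
Let $1\le s\le t$, and let $n$ be large in terms of $w$. For all integers $h_1,\ldots,h_s$ we have $S(h_1,\ldots,h_s)=O(n^{t+4^t})$. If the $h_l$ are distinct, then
$$S(h_1,\ldots,h_s)=1+O\Big(\frac1w+\sum_{l<l'}\big(\mathfrak S(h_l-h_{l'})-1\big)\Big),$$
where $\mathfrak S(h):=\prod_{p\mid h,\ p\nmid W}(1+2^\Gamma/p)$ and $\Gamma$ is a positive integer depending only on $t$.
\end{proposition}

The factors $\mathfrak S$ need not be close to $1$ for a given choice of blocks, but they are close to $1$ on average.

\begin{proposition}[Average of the singular factor]\label{series}
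There is a function $\epsilon(w)$, depending only on $b$ and $t$ and tending to zero as $w\to\infty$, such that uniformly in distinct $v,v'\in\Sigma^M$,
$$\E_\ii\,\mathfrak S(h(v)-h(v'))\le1+\epsilon(w)+o(1).$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} assuming Propositions \ref{level}, \ref{gy} and \ref{series}]
Remove from $A$ its elements below $b^{n/2}$. This changes $|A|$ by $o(|D|^n/n)$. Every remaining element $p$ exceeds $R$ and $W$, so it is coprime to $W$ and $\nu(p)=\vartheta\log R/c_\chi$. Define
$$\nu_\omega(v):=\nu(\Phi_\omega(v)),\qquad f_\omega(v):=\nu_\omega(v)1_A(\Phi_\omega(v)).$$
Let $\EE$ be the event that $(x_*,W)=1$. By \eqref{modW}, $f_\omega$ vanishes unless $\EE$ holds. We shall apply Theorem \ref{relative} with $\omega$ conditioned on $\EE$. By Lemma \ref{sample},
\begin{equation}\label{fmean}
\E f_\omega(v)\ge\frac\delta{3n}\cdot\frac{\vartheta\log R}{c_\chi}=c_1\delta\vartheta\qquad\hbox{for all }v,
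\end{equation}
where $c_1:=\theta\log b/(6tc_\chi)$ does not depend on $w$.

Given $\ii$ and the digits in positions below $n/2$, the variable $x_*$ is a translate of the variable $z$ of Proposition \ref{level}. We use this twice. First let $W_1$ be the product of the primes $p>b$ dividing $W$. The proposition, with $W'=b!$ and $q=W_1$, shows that $x_*$ is equidistributed modulo $W_1$ up to an error $o(1)$. Since $\prod_{p\le b}(1-1/p)\ge1/b$, we get
\begin{equation}\label{upper}
\P(\EE\mid\ii)\le\frac{\phi(W_1)}{W_1}+o(1)\le2b\vartheta\qquad\hbox{for all }\ii.
\end{equation}

Second, let $s\le t$ and $v^1,\ldots,v^s\in\Sigma^M$, and put $h_l:=h(v^l)$. By \eqref{nudef}, the function $x\mapsto\prod_l\nu(x+h_l)$ is a linear combination of indicator functions of residue classes. The moduli $q$ are coprime to $W$ and at most $R^{2t}=b^{\theta n}$. Each $q$ occurs in at most $\tau(q)^{2t}$ terms, and the coefficients are $O(n^t)$. The event $\EE$ depends only on $x_*$ modulo $W$. So Proposition \ref{level}, with $W'=W$ and exponent $2t$, gives
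\begin{equation}\label{compare}
\E\Big(1_\EE\prod_{l=1}^s\nu_\omega(v^l)\ \Big|\ \ii\Big)=\P(\EE\mid\ii)\,S(h_1,\ldots,h_s)+o(1),
\end{equation}
uniformly in $\ii$ and the $v^l$.

For $s=1$ and large $w$, Proposition \ref{gy} gives $S\le2$. Comparing \eqref{compare} with \eqref{fmean}, we find that $c_1\delta\vartheta\le2\P(\EE)+o(1)$. Hence
\begin{equation}\label{lower}
\P(\EE)\ge c_1\delta\vartheta/3.
\end{equation}

We can now check the hypotheses of Theorem \ref{relative}. By \eqref{fmean} and \eqref{upper},
$$\E(f_\omega(v)\mid\EE)\ge\delta':=\min\Big(1,\frac{c_1\delta}{2b}\Big)\qquad\hbox{for all }v.$$
Put $\eta:=\eta(k,\delta')$. This number does not depend on $w$. If the $v^l$ are distinct, then so are the $h_l$. In that case \eqref{upper}, \eqref{compare}, \eqref{lower} and Propositions \ref{gy} and \ref{series} give
$$\Big|\E\Big(\prod_l\nu_\omega(v^l)\ \Big|\ \EE\Big)-1\Big|\le\frac{6b}{c_1\delta}\,\E_\ii|S(h_1,\ldots,h_s)-1|+o(1)=O\Big(\frac{1/w+\epsilon(w)}\delta\Big)+o(1).$$
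Fix $w$ so large that the $O$-term is at most $\eta/2$. Then \eqref{lfc} holds for large $n$. For arbitrary $v^l$, \eqref{compare} and the first bound of Proposition \ref{gy} show that the conditional expectation is $O(n^{t+4^t})$. So \eqref{moment} holds for large $n$, with $B:=4(t+4^t)+1$.

Theorem \ref{relative} now provides an outcome $\omega$ and a line in $\Sigma^M$ which $\Phi_\omega$ maps into $A$. Its wildcard set $T$ satisfies $1\le|T|\le2\lambda(k,\delta',B)$. Let $v_j$, $j\notin T$, be its fixed letters. Then
$$a:=x_*+U\sum_{j\notin T}v_jb^{i_j},\qquad I:=\{i_j+lm:\ j\in T,\ 0\le l<r\}$$
have the required properties, and $|I|\le2\lambda r$ is bounded in terms of $b,m,\delta$.
\end{proof}

The remaining three propositions are proved independently of one another.

\section{Proof of Proposition \ref{level}}

Write $e(x):=e^{2\pi\sqrt{-1}x}$, let $\|x\|$ be the distance from $x$ to $\Z$, and put $F(\alpha):=|\E\,e(\alpha z)|$. In this section implied constants may also depend on $W'$ and $\Gamma$.

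By Fourier expansion, the maximum in the proposition is at most the average over $\beta\in\frac1{W'}\Z/\Z$ of $q^{-1}\sum_{a=1}^{q-1}F(a/q+\beta)$. Reduce the fractions $a/q$ to lowest terms. We have
$$\tau(q_1q_2)\le\tau(q_1)\tau(q_2),\qquad\tau(q_1)^\Gamma=O(q_1^{1/2}),\qquad\sum_{q_2\le b^n}\frac{\tau(q_2)^\Gamma}{q_2}=O(n^{2^\Gamma}).$$
So the sum to be estimated is
\begin{equation}\label{dyadic}
O\Big(n^{2^\Gamma}\max_\beta\sum_QQ^{-1/2}T(Q)\Big),\qquad T(Q):=\sum_{\substack{Q<q\le2Q\\(q,W')=1}}\ \sum_{\substack{a\bmod q\\(a,q)=1}}F\Big(\frac aq+\beta\Big),
\end{equation}
where $Q$ runs over the powers of two in $[1,b^{\theta n}]$. We shall prove that
\begin{equation}\label{two}
T(Q)=O\Big(Q^2\exp\Big(-\frac{cn}{\log2Q}\Big)\Big)\qquad\hbox{and}\qquad T(Q)=O(Q^{1/4}),
\end{equation}
for some $c=c(b,W')>0$. Using the first bound for $Q\le\exp(n^{1/3})$ and the second for larger $Q$ makes \eqref{dyadic} smaller than any fixed negative power of $n$, as required.

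Let $g$ be a positive difference of two elements of $D$. As $g<b$, every $q$ in $T(Q)$ is coprime to $gb$. From $|1+e(x)|\le2-8\|x\|^2$ we get $|\E_{x\in D}e(x\alpha)|\le1-8\|g\alpha\|^2/b$. Call an index $i$ \emph{large} for $\alpha$ if $\|gb^i\alpha\|\ge1/(2b)$, and put $\rho:=1-2/b^3$. Since the digits are independent,
\begin{equation}\label{decay}
F(\alpha)\le\rho^{\#\{n/2\le i<n:\ i\text{ is large for }\alpha\}}.
\end{equation}

Let $\alpha=a/q+\beta$ occur in $T(Q)$. Then $gb^i\alpha$ is never an integer, so $\|gb^i\alpha\|\ge1/(2QW')$. If $i$ is not large, then $\|gb^{i+1}\alpha\|=b\|gb^i\alpha\|$. So any run of consecutive indices which are not large has length $O(\log2Q)$. With \eqref{decay} this proves the first bound in \eqref{two}.

For the second, choose a positive integer $J=J(b)$ with $1+2b\rho^J\le b^{1/8}$, and set $\theta:=1/(10J)$. Put $H:=\lceil\log_b(4Q^2)\rceil$. For large $n$, the range $n/2\le i<n$ contains $J$ disjoint intervals of $H$ indices. By \eqref{decay} and the inequality of arithmetic and geometric means, it suffices to show for each such interval $[i_0,i_0+H)$ that
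\begin{equation}\label{window}
\sum_\alpha\rho^{J\#\{i_0\le i<i_0+H:\ i\text{ is large for }\alpha\}}=O(Q^{1/4}),
\end{equation}
where $\alpha$ runs over the points in $T(Q)$.

Let $s_j\in(-1/2,1/2]$ be congruent to $gb^{i_0+j}\alpha$ modulo $1$, and put $c_j:=bs_j-s_{j+1}$. Then $c_j$ is an integer with $|c_j|\le b$, and $c_j=0$ unless $i_0+j$ is large. Moreover
$$s_0=\sum_{j=0}^{H-1}c_jb^{-j-1}+s_Hb^{-H}.$$
So two points with the same sequence $(c_0,\ldots,c_{H-1})$ have values of $s_0$ less than $b^{-H}\le1/(4Q^2)$ apart. On the other hand, multiplication by $gb^{i_0}$ permutes the reduced fractions with each denominator $q$. Hence the values of $s_0$ for different $\alpha$ are at least $1/(4Q^2)$ apart, and the sequence determines $\alpha$. Summing over all sequences, we bound the left side of \eqref{window} by
$$(1+2b\rho^J)^H\le b^{H/8}=O(Q^{1/4}).$$
This proves Proposition \ref{level}. \qed

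\section{Proof of Proposition \ref{gy}}

We use the Fourier-analytic method of \cite[Section 10]{tao}, keeping track of the primes that divide the differences $h_l-h_{l'}$.

Expanding \eqref{nudef} writes $S(h_1,\ldots,h_s)$ as
\begin{equation}\label{expand}
\Big(\frac{\vartheta\log R}{c_\chi}\Big)^s\sum_{\mathbf d}\varrho(\mathbf d)\prod_{l=1}^s\mu(d_l)\mu(d'_l)\chi\Big(\frac{\log d_l}{\log R}\Big)\chi\Big(\frac{\log d'_l}{\log R}\Big).
\end{equation}
Here $\mathbf d=(d_l,d'_l)_{l\le s}$ runs over tuples of squarefree numbers coprime to $W$, and $\varrho(\mathbf d)$ is the density of the integers $x$ with $d_l,d'_l\mid x+h_l$ for all $l$. This density is at most the reciprocal of the least common multiple of the entries of $\mathbf d$. The sum is therefore at most $\prod_{p\le R}(1+4^s/p)=O(n^{4^s})$ in magnitude, which proves the first assertion.

Now suppose that the $h_l$ are distinct, and put $\Delta:=\prod_{l<l'}(h_l-h_{l'})$. In the rest of this section $i=\sqrt{-1}$. Fourier inversion applied to $e^x\chi(x)$ gives a rapidly decreasing function $\psi$ with
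$$\chi(x)=\int_\R\psi(u)e^{-(1+iu)x}\,du.$$
Differentiating, squaring, and integrating over $x>0$ gives
\begin{equation}\label{cchi}
\iint\frac{(1+iu)(1+iu')}{2+iu+iu'}\psi(u)\psi(u')\,du\,du'=c_\chi.
\end{equation}
Put $z_l:=(1+iu_l)/\log R$ and $z'_l:=(1+iu'_l)/\log R$. By the Chinese remainder theorem, the sum in \eqref{expand} equals
$$\int_{\R^{2s}}\Big(\prod_{p\nmid W}E_p\Big)\prod_{l=1}^s\psi(u_l)\psi(u'_l)\,du_l\,du'_l,$$
where
$$E_p:=\E_{x\bmod p}\prod_{l=1}^s\big(1-1_{p\mid x+h_l}\,p^{-z_l}\big)\big(1-1_{p\mid x+h_l}\,p^{-z'_l}\big).$$
The terms of the Euler product have total absolute value at most
$$\prod_p\big(1+4^sp^{-1-1/\log R}\big)=O\big((\log R)^{4^s}\big).$$
This justifies the interchange of sum and integral. Since $\psi$ decreases rapidly, it also lets us restrict to $|u_l|,|u'_l|\le(\log R)^{1/2}$, at a cost of $o(1)$ in \eqref{expand}.

We always have $E_p=1+O(1/p)$. If $p\nmid\Delta$, then $p$ divides at most one of the $x+h_l$, and so
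$$E_p=1-\sum_{l=1}^s\big(p^{-1-z_l}+p^{-1-z'_l}-p^{-1-z_l-z'_l}\big).$$
It follows that $E_p=E_p^*\big(1+O(p^{-2}+1_{p\mid\Delta}\,p^{-1})\big)$, with a constant depending only on $t$, where
$$E_p^*:=\prod_{l=1}^s\frac{(1-p^{-1-z_l})(1-p^{-1-z'_l})}{1-p^{-1-z_l-z'_l}}.$$
Every $p\nmid W$ exceeds $w$. Hence, for a constant $C_t$,
$$\prod_{p\nmid W}E_p=\Big(1+O\Big(\frac1w+\mathfrak P-1\Big)\Big)\prod_{p\nmid W}E^*_p,\qquad\mathfrak P:=\prod_{p\mid\Delta,\ p\nmid W}\Big(1+\frac{C_t}p\Big).$$
In the restricted range the $z_l,z'_l$ tend to zero uniformly, while $W$ is fixed. The simple pole of the Riemann zeta function at $1$ then gives
$$\prod_{p\nmid W}E_p^*=(1+o(1))\prod_{l=1}^s\frac1{\vartheta\log R}\cdot\frac{(1+iu_l)(1+iu'_l)}{2+iu_l+iu'_l}.$$
Insert these formulae into the integral. The integrand in \eqref{cchi} is absolutely integrable, so we can integrate the error terms trivially and then restore the full range in the main term. We find that
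$$S(h_1,\ldots,h_s)=1+O(1/w+\mathfrak P-1)$$
once $n$ is large in terms of $w$, uniformly in the $h_l$.

Finally choose $\Gamma$ with $2^\Gamma\ge(1+C_t)^{t^2}$, so that $(1+C_t/p)^{t^2}\le1+2^\Gamma/p$. If $s=1$ then $\mathfrak P=1$. Otherwise $\mathfrak P\le\max_{l<l'}\mathfrak S(h_l-h_{l'})$, because $\Delta$ is a product of fewer than $t^2$ differences. This proves Proposition \ref{gy}. \qed

\section{Proof of Proposition \ref{series}}\label{series-sec}

Put $h:=h(v)-h(v')$. As $0<|h|<b^n$, the number $h$ has $O(n)$ prime factors. Those exceeding $n^2$ contribute a factor $1+O(1/n)$ to $\mathfrak S(h)$. Let $\mathcal Q$ be the set of squarefree $q>1$ which are coprime to $W$ and have no prime factor exceeding $n^2$. Then
\begin{equation}\label{sing}
\E_\ii\,\mathfrak S(h)\le(1+o(1))\Big(1+\sum_{q\in\mathcal Q}\frac{\tau(q)^\Gamma}q\,\P(q\mid h)\Big).
\end{equation}

Choose $j$ with $v_j\ne v'_j$. Since $|v_j-v'_j|<b^m\le w$, each $q\in\mathcal Q$ is coprime to $bU(v_j-v'_j)$. Fix all the starting positions except $i_j$. The condition $q\mid h$ then determines $b^{i_j}$ modulo $q$. It therefore confines $i_j$ to at most one residue class modulo the multiplicative order $\ord_q(b)$, and so
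$$\P(q\mid h)\le\frac1{\ord_q(b)}+\frac1L.$$
The second term contributes at most $L^{-1}\prod_{p\le n^2}(1+2^\Gamma/p)=O((\log n)^{2^\Gamma}/L)=o(1)$ to the sum in \eqref{sing}. Every $q\in\mathcal Q$ exceeds $w$, so the first term contributes at most
$$\epsilon(w):=\sum_{q>w,\ (q,b)=1}\frac{\mu(q)^2\tau(q)^\Gamma}{q\,\ord_q(b)}.$$

It remains to see that this is the tail of a convergent series. This is a variant of a theorem of Romanoff \cite{romanoff}, and the usual argument applies. Every $q$ with $\ord_q(b)\le X$ divides $\prod_{l\le X}(b^l-1)$, a number with $O(X^2)$ prime factors. By Mertens' estimate, the sum of $\mu(q)^2\tau(q)^\Gamma/q$ over these $q$ is $O((\log2X)^{2^\Gamma})$. The terms with $2^{l-1}\le\ord_q(b)<2^l$ thus contribute $O(l^{2^\Gamma}2^{-l})$, which is summable in $l$. This proves Proposition \ref{series}, and completes the proof of Theorem \ref{main}. \qed

\section{Discussion}

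Theorem \ref{main} can be applied to the set of primes which lie on no line of primes with few wildcards. It then shows that for every $\eps>0$ there is $C$ such that, for large $n$, all but a proportion $\eps$ of the primes below $b^n$ lie on a line of primes with at most $C$ wildcards. By contrast, Tao \cite{tao-digit} showed that a positive proportion of the primes become composite when any single digit is altered.

The bound on the number of wildcards must depend on $\delta$. Allow all digits, take $m=1$, and let $A$ consist of the primes below $b^n$ in a most popular residue class modulo $b^h-1$. Any line in $A$ has $\sum_{i\in I}b^i$ divisible by $b^h-1$. A positive multiple of $b^h-1$ has digit sum at least $h(b-1)$, as one sees by repeatedly adding together its blocks of $h$ digits. So $|I|\ge h(b-1)$.

Our value of $C$ depends on the bounds in Theorem \ref{dhj} and is enormous. We do not know the least number of wildcards that occurs infinitely often in the full set of primes. In base ten it must be a multiple of $3$.

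Finally, the argument works for every digit set with at least two elements, but it does not produce any primes. The only missing input for a given $D$ is a lower bound of order $|D|^n/n$ for the number of primes in $\K_n$, along some sequence of $n$. Whenever such a bound is available, Theorem \ref{main} gives homothetic copies of every $\K_m$ among those primes.

\begin{thebibliography}{99}

\bibitem{cfz} D. Conlon, J. Fox, Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. \textbf{25} (2015), 733--762.

\bibitem{dm} C. Dartyge, C. Mauduit, \emph{Nombres presque premiers dont l'\'ecriture en base $r$ ne comporte pas certains chiffres}, J. Number Theory \textbf{81} (2000), 270--291.

\bibitem{fk} H. Furstenberg, Y. Katznelson, \emph{A density version of the Hales--Jewett theorem}, J. Anal. Math. \textbf{57} (1991), 64--119.

\bibitem{gowers} W. T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010), 573--606.

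\bibitem{gt} B. Green, T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem{hry} R. Han, Y. Rahimi, F. Yang, \emph{Primes with restricted-digit differences}, preprint, arXiv:2609.05810.

\bibitem{konyagin} S. Konyagin, \emph{Arithmetic properties of integers with missing digits: distribution in residue classes}, Period. Math. Hungar. \textbf{42} (2001), 145--162.

\bibitem{ls} J. Leng, M. Sawhney, \emph{Vinogradov's theorem for primes with restricted digits}, arXiv:2409.06894.

\bibitem{maynard} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. \textbf{217} (2019), 127--218.

\bibitem{mcd} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge Univ. Press, 148--188.

\bibitem{openai} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, 2026.

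\bibitem{polymath} D. H. J. Polymath, \emph{A new proof of the density Hales--Jewett theorem}, Ann. of Math. \textbf{175} (2012), 1283--1327.

\bibitem{rttv} O. Reingold, L. Trevisan, M. Tulsiani, S. Vadhan, \emph{Dense subsets of pseudorandom sets}, Proc. 49th IEEE FOCS (2008), 76--85.

\bibitem{romanoff} N. P. Romanoff, \emph{\"Uber einige S\"atze der additiven Zahlentheorie}, Math. Ann. \textbf{109} (1934), 668--678.

\bibitem{shao} X. Shao, \emph{Narrower arithmetic progressions in the primes}, preprint, arXiv:2611.23488.

\bibitem{tao} T. Tao, \emph{The Gaussian primes contain arbitrarily shaped constellations}, J. Anal. Math. \textbf{99} (2006), 109--176.

\bibitem{tao-digit} T. Tao, \emph{A remark on primality testing and decimal expansions}, J. Aust. Math. Soc. \textbf{91} (2011), 405--413.

\bibitem{tz} T. Tao, T. Ziegler, \emph{Narrow progressions in the primes}, Analytic Number Theory, Springer, 2015, 357--379.

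\bibitem{ww} A. Walker, A. Walker, \emph{Arithmetic progressions with restricted digits}, arXiv:1809.02430.

\bibitem{zhao} Y. Zhao, \emph{An arithmetic transference proof of a relative Szemer\'edi theorem}, Math. Proc. Cambridge Philos. Soc. \textbf{156} (2014), 255--261.

\end{thebibliography}

\end{document}
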